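\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Diffusive Lower Bounds]{Diffusive Lower Bounds for Transport at Quantum Hall Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

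\begin{document}

\begin{abstract}
Germinet, Klein, and Schenker showed that each band of a random Landau Hamiltonian contains an energy with transport exponent at least $1/4$. Scaling theory predicts the diffusive value $1/2$. We prove the lower bound $1/2$ for single-site potentials that cover the unit cell. We also show that, in a band with nonzero Chern number, the averaged $p$th moment of position at time $T$ is at least $T^{p/2-1}$ up to logarithmic factors, for every $p>2$. The same holds for disordered Chern insulators on the lattice, where in addition the mean square displacement grows at least like $\log T$. The proof adapts Glebe's argument that a Chern character vanishes when the curvature is small in an unnormalized Schatten norm.
\end{abstract}

\maketitle

\section{Introduction}

A random Hamiltonian $H$ on the plane is said to be {\em dynamically delocalized} at an energy $E$ if wave packets with energies near $E$ spread at least as fast as some power of time. To measure the rate, let $\chi_x$ be the projection onto the unit cell at $x\in\Z^2$, let $X=\sum_x x\chi_x$, and write $\langle F\rangle_T=\frac1T\int_0^\infty e^{-t/T}F(t)\,dt$. For a bounded, compactly supported function $\varphi$, put
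$$\cM_p(\varphi,T)=\Big\langle\E\,\big\|(1+|X|)^{p/2}e^{-itH}\varphi(H)\chi_0\big\|_2^2\Big\rangle_T,$$
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The {\em local transport exponent} of Germinet and Klein~\cite{GK} is
$$\beta(E)=\sup_{p>0}\ \inf_{J\ni E}\ \sup_{0\le\varphi\in C_c^\infty(J)}\ \liminf_{T\to\infty}\frac{\log_+\cM_p(\varphi,T)}{p\log T},$$
where $J$ runs over open intervals. The values $0$, $\frac12$, and $1$ correspond to localization, diffusion, and ballistic motion. We consider lattice models and random Landau Hamiltonians; see Definition~\ref{models}.

The Hall conductance is constant on intervals where localization holds, so localization must break down somewhere in a band with nonzero Chern number~\cite{Kunz}\cite{BES}\cite{AG}. Germinet and Klein showed that in dimension $d$ the exponent $\beta(E)$ is either $0$ or at least $\frac1{2d}$~\cite{GK}. Building on this, Germinet, Klein, and Schenker proved that when the bands of a random Landau Hamiltonian are disjoint, each contains an energy with $\beta(E)\ge\frac14$~\cite{GKS}. Their estimate is $\cM_p(\varphi,T)\ge cT^{p/4-6}$ for $p>24$, whenever $\varphi\ge0$ is smooth and equals $1$ near that energy. The method has since been applied to other Chern insulators~\cite{BOV}. To our knowledge, $\frac14$ is still the best exponent that has been proved.

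The scaling theory of the quantum Hall transition predicts diffusion at the critical energy~\cite{CD}\cite{Huckestein}. This leaves the question of whether transport at the transition is at least diffusive. We show that it is.

Let $I$ be a bounded interval and let $P=1_I(H)$. We call $P$ {\em localized} if its kernel decays rapidly on average (Definition~\ref{chern}). This holds if the endpoints of $I$ lie in spectral gaps or mobility gaps, and it allows one to define the Chern number $\Ch(P)$. The weight that has travelled a distance at least $\ell$ at times of order $T$ is
$$S_T(\ell)=\sum_{|x|\ge\ell}\big\langle\E\,\|\chi_xe^{-itH}P\chi_0\|_2^2\big\rangle_T.$$
Throughout, $r=1$ for lattice models and $r=(\log T)^2$ for Landau models. Our main result is the following.

\begin{theorem}\label{main}
Let $H$ be a lattice model or a Landau model. Suppose that $P=1_I(H)$ is localized and $\Ch(P)\ne0$. There are $c,\ell_0>0$ so that for all sufficiently large $T$,
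$$S_T(\ell)\ge\frac{c}{\ell^2\,r\log T}\qquad\text{whenever}\quad\ell_0\le\ell\le\frac cr\sqrt{\frac T{\log T}}.$$
Consequently, for every $p\ge2$ there is $c_p>0$ so that for all sufficiently large $T$,
$$\cM_p(1_I,T)\ge c_p\,T^{p/2-1}\,r^{1-p}(\log T)^{-p/2}.$$
\end{theorem}

Thus every moment of order $p>2$ grows like a power of time. The counting estimate used in the proof also allows us to locate the diffusive exponent at a single energy.

\begin{theorem}\label{gap}
For a lattice model or a Landau model, every energy $E$ satisfies $\beta(E)=0$ or $\beta(E)\ge\frac12$.
\end{theorem}

For Landau bands the two theorems give the following.

\begin{corollary}\label{landau}
Let $H$ be a Landau model with field strength $B$, whose random potential is bounded in absolute value by a constant smaller than $B$. Let $n\ge1$ and $I_n=[(2n-2)B,2nB]$. For every $p\ge2$ there is $c_p>0$ so that for all sufficiently large $T$,
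$$\cM_p(1_{I_n},T)\ge c_p\,T^{p/2-1}(\log T)^{-5p/2}.$$
Moreover, $I_n$ contains an energy $E$ with $\beta(E)\ge\frac12$.
\end{corollary}

On the lattice we also obtain a rate for the mean square displacement.

\begin{corollary}\label{msd}
For a lattice model satisfying the hypotheses of Theorem~\ref{main}, there is $c>0$ so that $\cM_2(1_I,T)\ge c\log T$ for all sufficiently large $T$.
\end{corollary}

Since $\frac12$ is the predicted value, we do not expect that exponent to be improvable, but we prove no upper bound. The term $-1$ in $T^{p/2-1}$ is probably not optimal: scaling theory suggests $T^{p/2-1/(2\nu)}$, where $\nu$ is the localization length exponent. For Landau models we require the single-site potential to be bounded below on a whole unit cell, and we do not treat smaller supports.

Section~2 contains the models and some standard facts. Section~3 defines a local index and relates it to the Chern number. Section~4 shows that this index vanishes if transport is slow and no short energy interval holds many states (Theorem~\ref{vanishing}). Section~5 bounds the number of states in short intervals, and Section~6 proves the results above.

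The key idea comes from Glebe's work on asymptotic representations of groups~\cite{Glebe}. There, a Chern character is written as a trace of curvature, H\"older's inequality bounds the trace by an unnormalized Schatten norm, and integrality turns a small bound into exact vanishing. In particular, a nonzero Chern character requires large dimension or a large failure of multiplicativity. We apply this to clusters of energy levels. Cut the band into clusters of width about $1/T$. In a box of side $L\ll\sqrt T$, each cluster holds only a few states. If these states move much less than $L$ in time $T$, then the curvature of each cluster is small in trace norm, so its index is zero. But the indices add up to the index of the band. The index we use is a version of the Bott index~\cite{EL}\cite{HL}, and the idea of assigning Chern numbers to individual levels of a disordered sample goes back to~\cite{Arovas}.

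\section{Preliminaries}

We write $\|\cdot\|_p$ for the unnormalized Schatten $p$-norm and $\|\cdot\|_\infty$ for the operator norm. For $\Lambda\subseteq\Z^2$ let $\chi_\Lambda=\sum_{x\in\Lambda}\chi_x$, and let $\Lambda_R=\{x\in\Z^2:|x|\le R\}$. Unnumbered constants $C,c>0$ may depend on the model and on the energy range, and may change from line to line.

\begin{definition}\label{models}
Let $(\omega_x)_{x\in\Z^2}$ be independent, identically distributed real random variables with a bounded, compactly supported density. We consider
$$H=H_\omega=H_0+V_\omega,\qquad V_\omega=\sum_{x\in\Z^2}\omega_xu_x,$$
in the following two settings.
\begin{enumerate}
\item In a {\em lattice model}, $\cH=\ell^2(\Z^2;\C^m)$, the operator $\chi_x$ is the projection onto the site $x$, and $u_x=\chi_x$. The operator $H_0$ is bounded, self-adjoint, and of finite range. For each $a\in\Z^2$ it commutes with a unitary $\tau_a$ satisfying $\tau_a\chi_x\tau_a^*=\chi_{x+a}$ for all $x$, such as an ordinary or magnetic translation.
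\item In a {\em Landau model}, $\cH=L^2(\R^2)$, the operator $\chi_x$ is multiplication by the indicator of the unit square centered at $x$, and $H_0=(-i\nabla-\mathbf A)^2$ with constant magnetic field $B>0$. Here $u_x=u(\cdot-x)$, where $u$ is bounded, compactly supported, and satisfies $u\ge c\chi_0$.
\end{enumerate}
\end{definition}

In both cases, conjugation by a (magnetic) translation shifts $\omega$. Hence quantities such as $\E\|\chi_x\varphi(H)\chi_y\|_2^2$ are unchanged when all the sites in them are shifted by the same vector. We refer to this as {\em covariance}. We always take each $\omega_x$ in the support of its distribution.

\begin{definition}\label{chern}
Let $P=1_I(H)$ and $P_{xy}=\chi_xP\chi_y$. We say that $P$ is {\em localized} if $\E\|P_{x0}\|_2^2=O(|x|^{-N})$ for every $N$. In that case its {\em Chern number} is
\begin{align*}
\Ch(P)&=2\pi i\,\E\Tr\big(\chi_0P\big[[X_1,P],[X_2,P]\big]\chi_0\big)\\
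&=2\pi i\sum_{y,z}(y_1z_2-y_2z_1)\,\E\Tr(P_{0y}P_{yz}P_{z0}).
\end{align*}
\end{definition}

Up to a sign convention, this is the change of the Hall conductance across $I$. In a Landau model, using the continuous position operator instead of $X$ changes the derivations $[X_j,\cdot]$ by inner ones and gives the same number. For localization of $P$ when the endpoints of $I$ lie in mobility gaps, see~\cite{AG}\cite{GK2}.

We will use the following standard facts.

\begin{proposition}\label{basic}
\begin{enumerate}
\item There is $\gamma>0$ so that $H+\gamma\ge1$ and $\|(H+\gamma)^{-1}\chi_x\|_2\le C$ for all $\omega$ and $x$. Hence $\|\varphi(H)\chi_x\|_2$ is uniformly bounded if $\varphi$ is bounded with compact support. (For Landau models this follows from the diamagnetic inequality~\cite{Simon}.)
\item For $q>0$ and $\varphi\in C_c^\infty(\R)$,
$$\E\|(1+|X|)^qe^{-itH}\varphi(H)\chi_0\|_2^2\le C_{q,\varphi}(1+|t|)^{m_q},$$
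where $m_q$ depends only on $q$. (This follows from the Combes--Thomas estimate and the Helffer--Sj\"ostrand formula; see~\cite{GK}.)
\item If the endpoints of $I$ lie outside the almost sure spectrum, then $P$ is localized. (This follows from the Combes--Thomas estimate and (1).)
\item Under the hypotheses of Corollary~\ref{landau}, $|\Ch(1_{I_n}(H))|=1$~\cite{BES}\cite{GKS}.
\end{enumerate}
\end{proposition}

The next lemma is the usual spectral averaging estimate~\cite{CH}.

\begin{lemma}\label{averaging}
Let $H'$ be self-adjoint, let $u\ge0$ be bounded, let $\im\zeta=\eta>0$, and let $G_s=(H'+su-\zeta)^{-1}$. For every Hilbert--Schmidt operator $A$,
$$\eta\int_\R\|G_su^{1/2}A\|_2^2\,ds\le\pi\|A\|_2^2.$$
\end{lemma}
\begin{proof}
For a unit vector $\psi$, let $k(s)=\langle\psi,u^{1/2}G_su^{1/2}\psi\rangle$. This function is holomorphic in the lower half-plane and continuous up to the real axis. There it satisfies $\im k(s)\ge|\im s|\,|k(s)|^2$, so $\im k\ge0$ and $|k(s)|\le1/|\im s|$. The Herglotz representation gives $\int_\R\im k(s)\,ds\le\pi$. For real $s$ we have $\im k(s)=\eta\|G_su^{1/2}\psi\|^2$. Now sum over a singular value decomposition of $A$.
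\end{proof}

For $s\in[0,1]$, let $\hat s=1$ if $s\ge\frac12$ and $\hat s=0$ otherwise. We use the same notation for the functional calculus. The first inequality below also appears in~\cite{Glebe}.

\begin{lemma}\label{scalar}
For $s\in[0,1]$,
$$|\hat s-s|\le2(s-s^2)\qquad\text{and}\qquad|\hat s-s-(2s-1)(s-s^2)|\le12(s-s^2)^2.$$
\end{lemma}
\begin{proof}
Both sides of each inequality are unchanged by $s\mapsto1-s$, so assume $s\le\frac12$. Then the left sides are $s$ and $3s^2-2s^3$, and $s\le2(s-s^2)$.
\end{proof}

\section{The Local Index}

Fix a smooth map $b$ from $\R^2$ to the rank one projections in $M_2(\C)$ that equals a constant $b_\infty$ outside the unit disc and has degree $\pm1$. We choose the orientation so that
$$\int_{\R^2}\tr\big(b[\partial_1b,\partial_2b]\big)=-2\pi i,$$
where $\tr$ is the trace on $M_2(\C)$. For $L\ge1$ put $b_x=b(x/L)$ and
$$Y=\sum_x\chi_x\otimes(b_x-b_\infty)\qquad\text{on }\cH\otimes\C^2.$$
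We identify an operator $A$ on $\cH$ with $A\otimes1$, and $b_\infty$ with $1\otimes b_\infty$. Then $b_\infty+Y$ is a projection, $\|Y\|_\infty\le1$, and $Y=\chi_{\Lambda_L}Y\chi_{\Lambda_L}$.

\begin{definition}\label{index}
Let $Q$ be a projection on $\cH$ with $\|Q\chi_x\|_2<\infty$ for all $x$. Define
$$e_Q=b_\infty+QYQ,\qquad D_Q=(1-Q)YQ,\qquad\ind(Q)=\Tr(\hat e_Q-b_\infty).$$
\end{definition}

Since $e_Q=Q(b_\infty+Y)Q+(1-Q)b_\infty$, we have $0\le e_Q\le1$ and
\begin{equation}\label{curvature}
e_Q-e_Q^2=D_Q^*D_Q=-Q[Y,Q][Y,Q].
\end{equation}
The last expression plays the role of the curvature form $q\,dq\,dq$ in~\cite{Glebe}. By H\"older's inequality, its trace norm is controlled by the Hilbert--Schmidt norm of $D_Q$.

\begin{lemma}\label{holder}
The index is a well-defined integer, and the following hold.
\begin{enumerate}
\item $|\ind(Q)|\le2\|D_Q\|_2^2$. In particular, $\ind(Q)=0$ if $\|D_Q\|_2\le\frac12$.
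\item $\big|\ind(Q)-\Tr\big((2b_\infty+2Y-1)D_Q^*D_Q\big)\big|\le12\|D_Q\|_\infty^2\|D_Q\|_2^2$.
\item If $Q_1\le Q$ are projections as in Definition~\ref{index}, and $\|D_{Q_1}\|_\infty,\|D_Q\|_\infty\le\frac14$, then $\ind(Q)=\ind(Q_1)+\ind(Q-Q_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\chi_{\Lambda_L}Q$ is Hilbert--Schmidt. Hence $D_Q$ is Hilbert--Schmidt and $QYQ$ is trace class. The trace of $QYQ$ is zero because $\tr(b_x-b_\infty)=0$. By Lemma~\ref{scalar} and~\eqref{curvature}, $\hat e_Q-e_Q$ is trace class. So $\hat e_Q-b_\infty$ is a trace class difference of projections, and its trace is an integer~\cite{ASS}. Moreover,
$$\ind(Q)=\Tr(\hat e_Q-e_Q).$$
Parts (1) and (2) now follow from Lemma~\ref{scalar}. For (2) we also use $D_Q^*D_Q=QD_Q^*D_QQ$.

For (3), put $Q_2=Q-Q_1$ and $O=Q_1YQ_2+Q_2YQ_1$. Then $O$ is trace class and $\|O\|_\infty\le\|D_{Q_1}\|_\infty\le\frac14$. By~\eqref{curvature} and Lemma~\ref{scalar}, the spectrum of $e_Q$ lies within $\frac18$ of $\{0,1\}$. Hence $\frac12$ is not in the spectrum of $e_Q-sO$ for $0\le s\le1$. The spectral projection of $e_Q-sO$ above $\frac12$ differs from $b_\infty$ by a trace class operator that depends continuously on $s$ in trace norm. The trace of this difference is an integer, so it is constant. At $s=1$ the operator is $b_\infty+Q_1YQ_1+Q_2YQ_2$. It is block diagonal, and the trace equals $\ind(Q_1)+\ind(Q_2)$.
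\end{proof}

We estimate commutators with $Y$ by separating short jumps from long ones.

\begin{lemma}\label{split}
There is an absolute constant $C_0\ge1$ with the following property. If $A$ is a contraction on $\cH$ and $1\le\ell\le L$, then $[Y,A]=A'+A''$, where
$$A'=A'\chi_{\Lambda_{3L}},\qquad\|A'\|_\infty\le\frac{C_0\ell}L,\qquad\|A''\|_2^2\le2\sum_{\substack{|x-y|\ge\ell\\x\in\Lambda_L\text{ or }y\in\Lambda_L}}\|\chi_xA\chi_y\|_2^2.$$
\end{lemma}
\begin{proof}
Fix a smooth function $\vartheta:\R^2\to[0,1]$ that equals $1$ on the unit disc and is supported in the disc of radius $2$. Put
$$A_\ell=\sum_{x,y}\vartheta\Big(\frac{x-y}\ell\Big)\chi_xA\chi_y,\qquad A'=[Y,A_\ell],\qquad A''=[Y,A-A_\ell].$$
The $(x,y)$ block of $[Y,A]$ is $\chi_xA\chi_y\otimes(b_x-b_y)$. It vanishes unless $x$ or $y$ lies in $\Lambda_L$, and $\|b_x-b_y\|_2^2\le2$. This gives the first and third claims.

Write $s_j\vartheta(s)=\int w_j(\xi)e^{i\xi\cdot s}d\xi$, where $w_j$ is a Schwartz function. Then
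$$[X_j,A_\ell]=\ell\int w_j(\xi)\,e^{i\xi\cdot X/\ell}Ae^{-i\xi\cdot X/\ell}\,d\xi,$$
so $\|[X_j,A_\ell]\|_\infty\le C\ell$. It follows that $\|[e^{i\xi\cdot X/L},A_\ell]\|_\infty\le C|\xi|\ell/L$. Integrating against the Fourier transform of $b-b_\infty$ gives the second claim.
\end{proof}

\begin{proposition}\label{nonzero}
If $P$ is localized, then $\E\ind(P)\to\Ch(P)$ as $L\to\infty$. If also $\Ch(P)\ne0$, there are $\pi_0,L_0>0$ so that
$$\Prob(\ind(P)\ne0)\ge\pi_0\qquad\text{for all }L\ge L_0.$$
\end{proposition}
\begin{proof}
Write $D=D_P=(1-P)[Y,P]$. The norms $\|P_{xy}\|_2$ are uniformly bounded, so $\E\|P_{x0}\|_2^4$ also decays faster than any power. Since $b$ is Lipschitz,
$$\|D\|_2^2\le\frac C{L^2}\sum_{x\in\Lambda_L\text{ or }y\in\Lambda_L}|x-y|^2\|P_{xy}\|_2^2.$$
By covariance and Minkowski's inequality, $\E\|D\|_2^4\le C$ uniformly in $L$.

Next apply Lemma~\ref{split} to $A=P$ with $\ell=\sqrt L$. Localization gives $\E\|A''\|_2^2\to0$. Since $\|D\|_\infty\le1$, it follows that $\E\|D\|_\infty^4\to0$. By the Cauchy--Schwarz inequality, the expectation of the error in Lemma~\ref{holder}(2) tends to zero.

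By~\eqref{curvature} and covariance, the expectation of the main term is
$$-\sum_{y,z}\E\Tr(P_{0y}P_{yz}P_{z0})\sum_x\tr\big((2b_x-1)(b_{x+y}-b_{x+z})(b_{x+z}-b_x)\big).$$
The coefficient $\E\Tr(P_{0y}P_{yz}P_{z0})$ decays rapidly in $y$ and $z$. The inner sum has at most $2|\Lambda_L|$ nonzero terms, so it is bounded by $C|y-z||z|$. For fixed $y,z$ it converges, as a Riemann sum, to
$$\int_{\R^2}\tr\big((2b-1)\,\partial_{y-z}b\,\partial_zb\big).$$
Since $2b-1$ anticommutes with the derivatives of $b$, the integrand is antisymmetric in the two directions. The integral therefore equals
$$(y_1z_2-y_2z_1)\int_{\R^2}\tr\big(b[\partial_1b,\partial_2b]\big)=-2\pi i\,(y_1z_2-y_2z_1).$$
Dominated convergence gives $\E\ind(P)\to\Ch(P)$.

Finally, $\E\ind(P)^2\le4\E\|D\|_2^4\le C$ by Lemma~\ref{holder}(1). The last claim follows from $\Prob(\ind(P)\ne0)\ge(\E\ind(P))^2/\E\ind(P)^2$.
\end{proof}

\section{Almost Flatness of Spectral Clusters}

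\begin{definition}\label{notation}
In this section $\omega$ is fixed. Let $T>0$, let $\ell\ge1$, let $K$ be a positive integer, and put
$$L=200\,C_0\sqrt K\,\ell,\qquad U_t=e^{-itH}P.$$
Define a measure $\mu$ on $\R$ and a number $\Theta\ge0$ by
$$\mu(J)=\|1_J(H)P\chi_{\Lambda_{3L}}\|_2^2,\qquad\Theta^2=2\sum_{\substack{|x-y|\ge\ell\\x\in\Lambda_L\text{ or }y\in\Lambda_L}}\big\langle\|\chi_xU_t\chi_y\|_2^2\big\rangle_T,$$
where both norms are taken on $\cH$. We call $\omega$ {\em crowded} if $\mu(J)>K$ for some interval $J$ of length at most $1200K/T$.
\end{definition}

Thus $\mu$ counts the states in the box, and $\Theta$ measures how many of them travel a distance at least $\ell$. By covariance,
\begin{equation}\label{theta}
\E\,\Theta^2\le4|\Lambda_L|\,S_T(\ell).
\end{equation}

\begin{lemma}\label{slow}
Let $-\infty\le a<a'<\infty$, let $Q=1_{(a,a']}(H)P$, and let
$$J'=(a-\tfrac1T,a]\cup(a',a'+\tfrac1T],$$
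where the first interval is omitted if $a=-\infty$. For $p=2$ and $p=\infty$,
$$\|D_Q\|_p\le5\big\langle\|[Y,U_t]Q\|_p\big\rangle_T+\sqrt{2\mu(J')}.$$
\end{lemma}
\begin{proof}
Write
$$1-Q=(1-P)+1_{J'}(H)P+A_-+A_+,$$
where $A_-=1_{(-\infty,a-1/T]}(H)P$ and $A_+=1_{(a'+1/T,\infty)}(H)P$. We estimate the four resulting pieces of $D_Q$.

For every $t$ we have $(1-P)[Y,U_t]Q=(1-P)YQe^{-itH}$. Hence
$$\|(1-P)YQ\|_p\le\big\langle\|[Y,U_t]Q\|_p\big\rangle_T.$$
Since $Y=\chi_{\Lambda_L}Y$, we also have $\|1_{J'}(H)PYQ\|_p\le\sqrt{2\mu(J')}$. The factor $2$ comes from $\C^2$.

Now let $W=A_+YQ$, let $H_P$ be the bounded operator $HP$, and put
$$W(t)=e^{itH_P}We^{-itH_P},\qquad\overline W=\langle W(t)\rangle_T.$$
We have $W(t)-W=e^{itH_P}A_+[Y,U_t]Q$, so
$$\|\overline W-W\|_p\le\big\langle\|[Y,U_t]Q\|_p\big\rangle_T.$$
Integration by parts gives $i[H_P,\overline W]=(\overline W-W)/T$. Moreover, $\overline W=A_+\overline WQ$, and $\|e^{-sH_P}A_+\|_\infty\|Qe^{sH_P}\|_\infty\le e^{-s/T}$ for $s\ge0$. Therefore
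$$\overline W=\int_0^\infty e^{-sH_P}[H_P,\overline W]e^{sH_P}\,ds,\qquad\|\overline W\|_p\le T\|[H_P,\overline W]\|_p=\|\overline W-W\|_p.$$
It follows that $\|W\|_p\le2\langle\|[Y,U_t]Q\|_p\rangle_T$. The same bound holds for $A_-YQ$, by reversing the sign of $s$. Adding the four estimates proves the lemma.
\end{proof}

\begin{theorem}\label{vanishing}
If $\omega$ is not crowded and $\Theta\le\frac1{100}$, then $\ind(P)=0$.
\end{theorem}
\begin{proof}
Divide $\R$ into consecutive intervals of length $600K/T$. Each has $\mu$-measure at most $K$ and contains $200K$ disjoint closed intervals of length $2/T$. So we may choose one point $E_j$ in each, in increasing order, with
$$\mu\big([E_j-\tfrac1T,E_j+\tfrac1T]\big)\le\tfrac1{200}.$$
Since $E_j-E_{j-1}\le1200K/T$, we also have $\mu((E_{j-1},E_j])\le K$. Put
$$P_j=1_{(-\infty,E_j]}(H)P,\qquad Q_j=P_j-P_{j-1}.$$

Applying Lemma~\ref{split} to $A=U_t$ gives
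$$\big\langle\|[Y,U_t]\|_\infty\big\rangle_T\le\frac{C_0\ell}L+\Theta,\qquad\big\langle\|[Y,U_t]Q_j\|_2\big\rangle_T\le\frac{C_0\ell}L\sqrt{2K}+\Theta.$$
The second estimate uses $A'=A'\chi_{\Lambda_{3L}}$ and the bound on the measure of the cluster. By the choice of $L$, both right sides are at most $\frac1{50}$. Lemma~\ref{slow} now gives
$$\|D_{P_j}\|_\infty\le\tfrac1{10}+\tfrac1{10}<\tfrac14,\qquad\|D_{Q_j}\|_2\le\tfrac1{10}+\sqrt{\tfrac1{50}}<\tfrac12.$$
By Lemma~\ref{holder}(1), $\ind(Q_j)=0$. By Lemma~\ref{holder}(3), $\ind(P_j)=\ind(P_{j-1})$ for every $j$. Since $P_j=0$ for very negative $j$ and $P_j=P$ for large $j$, we conclude that $\ind(P)=0$.
\end{proof}

\section{Counting States in Short Intervals}

Throughout this section, $E$ ranges over a fixed compact interval, $T\ge3$, and $\frac1T\le\eta\le1$. We write $G=G_\omega=(H_\omega-E-i\eta)^{-1}$. The first lemma says that one site acts on $G$ essentially like a perturbation of rank $r$. For Landau models we use the Dirichlet decoupling argument of~\cite{HKNSV}.

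\begin{lemma}\label{rank}
For all $\omega$ and $x$ there is a projection $\Pi$ of rank at most $Cr$ so that
$$\|Gu_x^{1/2}(1-\Pi)\|_2=\|G^*u_x^{1/2}(1-\Pi)\|_2\le C.$$
\end{lemma}
\begin{proof}
The equality holds because $G$ is normal. For a lattice model, take $\Pi=\chi_x$.

For a Landau model, let $H_\Omega$ be the Dirichlet restriction of $H$ to the disc $\Omega$ of radius $R$ about $x$, where $R$ is large. By the Feynman--Kac--It\^o formula~\cite{Simon}, the kernel of $e^{-H}-e^{-H_\Omega}$ is bounded in absolute value by $C$ times the corresponding kernel for the Laplacian. Likewise, for $0<t\le1$, the kernel of $e^{-tH_\Omega}$ is bounded by $C$ times the free heat kernel. The Gaussian bound on the probability that Brownian motion leaves $\Omega$ then gives
$$\|(e^{-H}-e^{-H_\Omega})u_x^{1/2}\|_2\le Ce^{-cR^2},\qquad\Tr e^{-tH_\Omega}\le CR^2/t\quad(0<t\le1).$$
Taking $t=R^{-2}$ shows that $H_\Omega$ has at most $CR^4$ eigenvalues below $R^2$. Taking $t=1$ shows that
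$$\|1_{[R^2,\infty)}(H_\Omega)e^{-H_\Omega}\|_2^2\le CR^2e^{-R^2}.$$
With $R^2$ a large multiple of $\log T$, we find that $e^{-H}u_x^{1/2}$ is the sum of an operator of rank at most $Cr$ and an operator of Hilbert--Schmidt norm at most $1/T$.

Let $F=1_{(-\infty,E+1]}(H)$. Then
$$Gu_x^{1/2}=\big(GFe^H\big)e^{-H}u_x^{1/2}+\big(G(1-F)(H+\gamma)\big)(H+\gamma)^{-1}u_x^{1/2}.$$
The two operators in large parentheses have norms at most $CT$ and $C$, respectively. By Proposition~\ref{basic}(1), $Gu_x^{1/2}$ is therefore the sum of an operator of rank at most $Cr$ and an operator of Hilbert--Schmidt norm at most $C$. Let $1-\Pi$ be the projection onto the kernel of the finite rank part.
\end{proof}

For a finite set $\Lambda\subseteq\Z^2$, define
$$Z_x=\eta^2\|Gu_x^{1/2}\|_2^2,\qquad Z=\sum_{x\in\Lambda}Z_x.$$
These are bounded random variables. Let $\E_x$ denote the expectation over $\omega_x$ alone.

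\begin{lemma}\label{influence}
There is a number $\kappa=Cr$, independent of $\Lambda$, with the following properties.
\begin{enumerate}
\item $\E_xZ_x\le\kappa\eta$.
\item If $\omega$ and $\omega'$ differ at only one site, then $|Z(\omega)-Z(\omega')|\le\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix all variables other than $\omega_x$, and let $G_s$ be the resolvent when $\omega_x=s$. Fix $s_0$ in the support of the distribution. Let $\Pi$ be given by Lemma~\ref{rank} for $\omega_x=s_0$, and put $A=G_{s_0}u_x^{1/2}(1-\Pi)$. The resolvent identity gives
$$G_su_x^{1/2}=G_su_x^{1/2}\Pi+A-(s-s_0)\,G_su_x^{1/2}\big(u_x^{1/2}A\big).$$
Neither $\Pi$ nor $A$ depends on $s$. Since the density is bounded and compactly supported, Lemma~\ref{averaging} yields
$$\E_xZ_x\le C\big(\eta\|\Pi\|_2^2+\eta^2\|A\|_2^2+\eta\|A\|_2^2\big)\le Cr\eta.$$

(2) Suppose the two configurations differ at $y$, and write $G'=G_{\omega'}$. Then
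$$G-G'=(\omega_y'-\omega_y)\big(Gu_y^{1/2}\big)\big(G'^*u_y^{1/2}\big)^*.$$
By Lemma~\ref{rank} and H\"older's inequality, this is the sum of an operator of rank at most $Cr$ and an operator of trace norm at most $C$. Since $\|G-G'\|_\infty\le2/\eta$, the finite rank part has norm at most $C/\eta$. Hence $\eta\|G-G'\|_1\le Cr$. As $\eta G^*G=\im G$, we have
$$Z(\omega)-Z(\omega')=\eta\im\Tr\Big((G-G')\sum_{x\in\Lambda}u_x\Big).$$
The sum $\sum_{x\in\Lambda}u_x$ is bounded independently of $\Lambda$, which proves (2).
\end{proof}

The next estimate uses the device of freezing one site from the eigenvalue counting estimates of Combes, Germinet, and Klein~\cite{CGK}. Here it is applied in infinite volume.

\begin{proposition}\label{counting}
There is a constant $C_1$ so that for all finite $\Lambda\subseteq\Z^2$ and all $K,\sigma>0$,
$$\Prob\Big(\|1_{[E-\eta,E+\eta]}(H)\chi_\Lambda\|_2^2>K\Big)\le\exp\Big(e^\sigma\eta|\Lambda|-\frac{\sigma K}{C_1r}\Big).$$
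\end{proposition}
\begin{proof}
Let $Z^{(x)}$ be the value of $Z$ when $\omega_x$ is replaced by a fixed point of the support. It does not depend on $\omega_x$. For $\lambda\ge0$, Lemma~\ref{influence} gives
$$\E\big[Z_xe^{\lambda Z}\big]\le e^{\lambda\kappa}\,\E\big[Z_xe^{\lambda Z^{(x)}}\big]\le\kappa\eta\,e^{\lambda\kappa}\,\E e^{\lambda Z^{(x)}}\le\kappa\eta\,e^{2\lambda\kappa}\,\E e^{\lambda Z}.$$
Summing over $x\in\Lambda$, we obtain
$$\frac d{d\lambda}\log\E e^{\lambda Z}\le\kappa\eta|\Lambda|e^{2\lambda\kappa}.$$
Hence $\log\E e^{\lambda Z}\le\eta|\Lambda|e^{2\lambda\kappa}$. Since $1_{[E-\eta,E+\eta]}(H)\le2\eta^2G^*G$ and $\chi_x\le Cu_x$, the quantity in the statement is at most $CZ$. Apply Markov's inequality with $\lambda=\sigma/(2\kappa)$.
\end{proof}

\section{Proof of Main Results}

We begin with Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{main}]
Use the notation of Definition~\ref{notation}, with $\ell\ge\ell_0:=\max(1,L_0)$. Suppose that $\omega$ is crowded with probability at most $\pi_0/2$. By Proposition~\ref{nonzero} and Theorem~\ref{vanishing}, we then have $\Theta>\frac1{100}$ with probability at least $\pi_0/2$. Since $|\Lambda_L|\le CK\ell^2$, equation~\eqref{theta} gives
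\begin{equation}\label{tail}
S_T(\ell)\ge\frac c{K\ell^2}.
\end{equation}

It remains to choose $K$. Put $\eta=1200K/T$ and assume $\eta\le1$. There is a set of at most $CT$ energies $E\in\overline I$ so that every subinterval of $I$ of length at most $\eta$ lies in one of the intervals $[E-\eta,E+\eta]$. Applying Proposition~\ref{counting} to each of these with $\Lambda=\Lambda_{3L}$, we get
\begin{equation}\label{crowded}
\Prob(\omega\text{ is crowded})\le C_2T\exp\Big(\frac{C_2e^\sigma K^2\ell^2}T-\frac{\sigma K}{C_1r}\Big)
\end{equation}
for a constant $C_2$ and every $\sigma>0$.

Take $\sigma=1$ and $K=\lceil3C_1r\log T\rceil$. If $\ell\le\frac cr\sqrt{T/\log T}$ with $c$ small, then the first term in the exponential is at most $\log T$. The right side of~\eqref{crowded} is then at most $C_2/T$. So~\eqref{tail} holds for all large $T$, which is the first claim. The second follows from $\cM_p(1_I,T)\ge\ell^pS_T(\ell)$, by taking the largest admissible $\ell$.
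\end{proof}

\begin{proof}[Proof of Corollary~\ref{msd}]
Here $r=1$. In~\eqref{crowded}, take $\sigma=\frac12\log T$, $K=\lceil4C_1\rceil$, and $\ell\le T^{1/4}$. The right side is at most $C/T$. Hence, for large $T$, inequality~\eqref{tail} gives $S_T(\ell)\ge c\ell^{-2}$ for $\ell_0\le\ell\le T^{1/4}$. Therefore
$$\cM_2(1_I,T)\ge\int_0^\infty2\ell\,S_T(\ell)\,d\ell\ge c\log T.\qedhere$$
\end{proof}

Theorem~\ref{gap} does not involve the index. Its proof uses Proposition~\ref{counting} to show that subdiffusive transport at one time forces confinement for a much longer time.

\begin{proof}[Proof of Theorem~\ref{gap}]
Suppose that $\beta(E_0)<\frac12-2\delta$ for some $\delta>0$. Fix $q>0$ and $a>1$. Let $p$ be large, depending only on $q$, $a$, and $\delta$. There is a bounded open interval $J\ni E_0$ so that every nonnegative $\varphi_0\in C_c^\infty(J)$ satisfies
\begin{equation}\label{subdiffusive}
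\cM_p(\varphi_0,T)\le T^{p(1/2-2\delta)}
\end{equation}
for arbitrarily large $T$. Let $\varphi\in C_c^\infty(J)$, and choose such a $\varphi_0$ equal to $1$ near $\supp\varphi$. We claim that
\begin{equation}\label{confined}
\cM_q(\varphi,T^a)\le T^{q/2}
\end{equation}
for every sufficiently large $T$ satisfying~\eqref{subdiffusive}. The term with index $q$ in the definition of $\beta(E_0)$ is then at most $\frac1{2a}$. Since $q$ and $a$ are arbitrary, it follows that $\beta(E_0)=0$.

To prove the claim, put $\ell=T^{1/2-\delta}$ and $\eta=T^{\delta-1}$. Call a quantity {\em negligible} if it is $O(T^{-N})$, where $N$ can be made arbitrarily large by increasing $p$. Call an operator negligible if its norm is.

Write $\varphi$ as a sum of $O(T)$ smooth functions, each supported in an interval $[E-\eta,E+\eta]$ that meets $\supp\varphi$, and with $j$th derivative $O(\eta^{-j})$ for every $j$. Let $f$ be one of them. Choose real smooth functions $h$ and $g$, supported in $[E-3\eta,E+3\eta]$ and satisfying the same derivative bounds, so that
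$$h(\lambda)=\lambda-E\text{ on }\supp f,\qquad0\le g\le1,\qquad g=1\text{ on }\supp h.$$

\smallskip
{\em Step 1: the three functions have short range.} Let $\psi\in\{f,g,h\}$. For large $T$ we have $\psi=\psi\varphi_0$. Hence $\psi(H)=\int w(t)e^{-itH}\varphi_0(H)\,dt$, where $|w(t)|\le C_j\eta(1+\eta|t|)^{-j}$ for every $j$. The function
$$s(t)=\sum_{|x|\ge\ell}\E\|\chi_xe^{-itH}\varphi_0(H)\chi_0\|_2^2$$
is bounded. It is also even, by covariance and taking adjoints. By~\eqref{subdiffusive}, $\langle s\rangle_T\le T^{-p\delta}$. Splitting the integral at $|t|=T$, we find
$$\Big(\sum_{|x|\ge\ell}\E\|\chi_x\psi(H)\chi_0\|_2^2\Big)^{1/2}\le\int|w(t)|s(t)^{1/2}dt\le CT^{\delta-p\delta/2}+C_jT^{-\delta(j-1)}.$$
This is negligible. By covariance and Markov's inequality, outside an event of negligible probability, the sum
$$\sum_{y\in\Lambda_T}\ \sum_{|x-y|\ge\ell}\|\chi_x\psi(H)\chi_y\|_2^2$$
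is negligible for all three choices of $\psi$.

\smallskip
{\em Step 2: there is an annulus with few states.} Put
$$k=\lceil(\log T)^2\rceil,\qquad K=\lceil(\log T)^4\rceil,\qquad v=(2k+2)\ell,\qquad R=(4K+1)v.$$
Then $\eta R^2\to0$ and $R=o(\sqrt T)$. Apply Proposition~\ref{counting} with $3\eta$ in place of $\eta$ and with $\sigma=1$. Outside an event of probability at most $Ce^{-c(\log T)^2}$, we have $\|g(H)\chi_{\Lambda_R}\|_2^2\le K$. One of the $4K$ annuli
$$\Gamma=\{x:jv<|x|\le(j+1)v\},\qquad1\le j\le4K,$$
then satisfies $\|g(H)\chi_\Gamma\|_\infty\le\frac12$. Fix this annulus, and let $R'=(j+\frac12)v$ be its middle radius.

\smallskip
{\em Step 3: the annulus is a barrier.} Work outside the exceptional events of Steps 1 and 2. For $0\le i\le k$, let
$$\Gamma_i=\big\{x:\big||x|-R'\big|<(i+1)\ell\big\}\subseteq\Gamma.$$
By Step 1, the operator $(1-\chi_{\Gamma_{i+1}})g(H)\chi_{\Gamma_i}$ is negligible for $i<k$. Inserting these projections between the factors shows that $\|g(H)^k\chi_{\Gamma_0}\|_\infty$ is at most $2^{-k}$ plus a negligible quantity. Since $h=hg^k$, the operator $h(H)\chi_{\Gamma_0}$ is negligible.

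Let $\Phi=\chi_{\Lambda_{R'}}$. Every site of $\Lambda_{R'}\setminus\Gamma_0$ is at distance more than $\ell$ from the complement of $\Lambda_{R'}$. So, by Step 1 again, $(1-\Phi)h(H)\Phi$ is negligible, and hence so is $[h(H),\Phi]$. Since $e^{-itH}f(H)=e^{-itE}e^{-ith(H)}f(H)$, we obtain
$$\|(1-\Phi)e^{-itH}f(H)\chi_0\|_2\le\|(1-\Phi)f(H)\chi_0\|_2+C|t|\,\|[h(H),\Phi]\|_\infty.$$
The right side is at most $1+|t|$ times a negligible quantity.

On the exceptional events we use the uniform bound in Proposition~\ref{basic}(1). Summing over the $O(T)$ pieces $f$ gives
$$\E\|(1-\chi_{\Lambda_R})e^{-itH}\varphi(H)\chi_0\|_2^2\le CT^{-N}(1+|t|)^2,$$
where $N$ is as large as we wish. By the Cauchy--Schwarz inequality and Proposition~\ref{basic}(2),
$$\E\|(1+|X|)^{q/2}e^{-itH}\varphi(H)\chi_0\|_2^2\le CR^q+CT^{-N/2}(1+|t|)^{1+m_q/2}.$$
Choose $p$ so that $N>a(2+m_q)$, and average over $t$ with time scale $T^a$. Since $R=o(\sqrt T)$, this proves~\eqref{confined}.
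\end{proof}

\begin{remark}
For lattice models, Section~5 and the last proof use the dimension only through the estimate $|\Lambda_R|\le CR^2$. For the Anderson model on $\Z^d$ with $d\ge2$ and a bounded, compactly supported density, the same proof with $\ell=T^{1/d-\delta}$ shows that $\beta(E)=0$ or $\beta(E)\ge\frac1d$. This doubles the minimal rate $\frac1{2d}$ of~\cite{GK} for these models.
\end{remark}

Finally, we prove Corollary~\ref{landau}.

\begin{proof}[Proof of Corollary~\ref{landau}]
The Landau levels are $(2n-1)B$, so the endpoints of $I_n$ lie in spectral gaps. By Proposition~\ref{basic}(3) and (4), Theorem~\ref{main} applies. With $r=(\log T)^2$, it gives the moment bound. By the theorem of Germinet, Klein, and Schenker quoted in the introduction~\cite{GKS}, the interval $I_n$ contains an energy $E$ with $\beta(E)\ge\frac14$. By Theorem~\ref{gap}, $\beta(E)\ge\frac12$.
\end{proof}

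\end{document}
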